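\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\title{Interior points of projections and Marstrand theorems for curves of subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\hd}{\dim_{\rm H}}
\newcommand{\pd}{\dim_{\rm P}}
\newcommand{\proj}{\operatorname{proj}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that if $E\subset\R^n$ is a Borel set of Hausdorff dimension $s>m+1$, then its projections onto $m$-dimensional subspaces have interior points, except for a set of subspaces of codimension at least $s-m-1$. Both numbers are sharp for all $n$, $m$ and $s$. For almost every subspace, \emph{every} fibre over some open set meets $E$ in dimension at least $s-m-\epsilon$. We also find exactly how large a set of directions of $k$-planes must be to force positive Lebesgue measure, and we prove Marstrand's dimension theorem for a dense set of curves in every Grassmannian. The proofs use the recently obtained Kakeya maximal inequality.
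\end{abstract}

\section{Introduction}

Let $E\subset\R^n$ be a Borel set of Hausdorff dimension $s>m$. The projection and slicing theorems of Marstrand and Mattila, see \cite{Mar,Mat1}, say that for almost every $m$-dimensional subspace $V$ the projection $\proj_VE$ has positive measure, and that the fibres over a set of positive measure meet $E$ in dimension at least $s-m-\epsilon$. It is a long-standing problem to decide when `positive measure' can be replaced by `non-empty interior'. Falconer and O'Neil \cite{FO} and Peres and Schlag \cite{PS} found interior points in almost all projections when $s>2m$, while Besicovitch sets show that $s=m+1$ is not enough. The relation of this problem to Kakeya-type sets is studied in the recent paper \cite{HLS}.

We shall prove that $m+1$ is the true threshold, for slices as well as for projections. We shall also determine the size of the exceptional set: the subspaces $V$ for which $\proj_VE$ has empty interior form a set of dimension at most $m(n-m)+m+1-s$, and this is attained for every $s\in[m+1,n]$. Falconer and Mattila \cite{FM} studied strong projection theorems, in which one exceptional set serves for all large subsets of $E$, and observed that for interior points this fails if `large' means `of positive measure'. We obtain a strong version in which any set of dimension less than $s-m$ may be removed from $E$. The same proof gives the sharp condition on a set of directions of $k$-planes, $k\geq2$, under which a set meeting a plane in each of these directions in positive measure has positive volume.

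The paper \cite{FM} closes with the difficulty that Marstrand's theorem may fail for families of projections with few parameters. In the last section we show that, nevertheless, every smooth curve in every Grassmannian can be approximated by analytic curves along which the strong Marstrand theorem for dimension holds. This falls short of the expected result, which is that only linear obstructions matter.

Our main tool is the Kakeya maximal inequality. In the plane it is due to C\'ordoba \cite{Cor}. In all dimensions it follows by standard implications, see \cite{Tao}, from the local smoothing theorem in the 2026 preprint \cite{OAI}; see also \cite{Wan}. We rely on that preprint only through Theorem \ref{kak} below. The idea of combining a Kakeya estimate in a lower dimension with $L^2$ smoothing is Bourgain's \cite{Bou}. Projections of fractal measures need not have the $L^p$ bounds that this usually requires, so we apply the Kakeya estimate only to the sets where their Littlewood--Paley pieces are not small.

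\section{Marstrand theorems for every fibre}

Let $G_{n,m}$ be the Grassmannian of $m$-dimensional subspaces of $\R^n$, which has dimension $m(n-m)$. Lebesgue and Hausdorff measures are written $\cL^n$ and $\cH^s$, and $N_\delta(S)$ is the least number of closed balls of radius $\delta$ covering $S$. We write $a\lesssim b$ if $a\leq Cb$ with $C$ independent of the scale $\delta$.

The Kakeya maximal inequality in $\R^d$ states that the maximal average over $\delta$-tubes of unit length in a given direction is an operator from $L^d(\R^d)$ to $L^d(S^{d-1})$ of norm at most $C_\epsilon\delta^{-\epsilon}$, for every $\epsilon>0$. Taking $d=m+1$ and applying it to the characteristic function of a $C\delta$-neighbourhood of $S$ gives the form that we need.

\begin{theo}\label{kak}
Let $m\geq1$, $R\geq1$ and $\epsilon>0$. There is a constant $C$ such that the following holds for all $0<\delta,\lambda\leq1$ and all Borel sets $S\subset[-R,R]^{m+1}$. If $\Theta$ is the set of $v\in[-R,R]^m$ such that $\cL^1\{\tau:(x+\tau v,\tau)\in S\}\geq\lambda$ for some $x\in\R^m$, then
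$$N_\delta(\Theta)\leq C\delta^{1-\epsilon}\lambda^{-m-1}N_\delta(S).$$
\end{theo}

We shall often use the following consequence of \cite[Theorem 7.7]{Mat1}.

\begin{lem}\label{slice}
Let $A\subset\R^p\times\R^q$. If the sections $\{y:(x,y)\in A\}$ are non-empty and have dimension at least $u$ for all $x$ in a set of positive $\cL^p$ measure, then $\hd A\geq u+p$.
\end{lem}

Our main result is the following.

\begin{theo}\label{main}
Let $1\leq m\leq n-2$, let $E\subset\R^n$ be a Borel set with $s=\hd E>m+1$, and let $1\leq t<s-m$. Then there is a set $X\subset G_{n,m}$ with
$$\hd X\leq m(n-m)+m+t-s$$
such that for every $V\in G_{n,m}\setminus X$ there is a non-empty open set $U\subset V$ with
$$\hd\big(E\cap\proj_V^{-1}\{y\}\big)\geq t\quad\mbox{for all }y\in U.$$
If $0<\cH^s(E)<\infty$, we may also require that $\cH^s(E\setminus\proj_V^{-1}U)=0$. In particular, taking $t=1$,
\begin{equation}\label{exc}
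\hd\{V:\proj_VE\mbox{ has empty interior}\}\leq m(n-m)+m+1-s.
\end{equation}
\end{theo}

Peres and Schlag \cite{PS} proved \eqref{exc} with $2m$ in place of $m+1$, and hence when $m=1$. We shall deduce the theorem from a statement about measures. Fix a smooth function $\chi\geq0$ of integral $1$ supported in the unit ball of $\R^n$, and write $\chi_i(y)=2^{in}\chi(2^iy)$.

\begin{prop}\label{key}
Let $m\geq1$, $t>1$ and $m+t<s\leq n$. Let $\mu$ be a finite measure on $\R^n$ with compact support such that
\begin{equation}\label{energy}
\int|\widehat\mu(\xi)|^2(1+|\xi|)^{s-n}\,d\xi<\infty.
\end{equation}
Then there is $X\subset G_{n,m}$ with $\hd X\leq m(n-m)+m+t-s$ such that for all $V\in G_{n,m}\setminus X$:

$({\rm i})$ there is an open set $U\subset V$ such that $\mu(\R^n\setminus\proj_V^{-1}U)=0$ and $\hd(\spt\mu\cap\proj_V^{-1}\{y\})\geq t$ for all $y\in U$;

$({\rm ii})$ for every $y\in V$, $\liminf_{i\to\infty}\mu*\chi_i<\infty$ at $\cL^{n-m}$-almost all points of $\proj_V^{-1}\{y\}$.
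\end{prop}

\begin{proof}
Put $d=m+1$, $l=n-d$, $u=t-1$ and $c=s-m-t$. Then $0<u<l$, $0<c<n$ and $u-l=s-n-c$. We write points of $\R^n$ as $(w,z)\in\R^d\times\R^l$. Let $\cS$ be the Sobolev space on $\R^l$ with norm given by
$$\|f\|^2=\int|\widehat f(\zeta)|^2(1+|\zeta|)^{u-l}\,d\zeta.$$
A non-zero compactly supported measure in $\cS$ has finite $u$-energy, so its support has dimension at least $u$, see \cite[Chapters 8 and 12]{Mat1}.

We need a kernel with vanishing moments. Define numbers $\pi_j$ and functions $\varphi_i,\psi_i$ by
$$\sum_{j=0}^n\pi_jx^j=\prod_{r=1}^n\frac{x-2^{-r}}{1-2^{-r}},\qquad \varphi_i=\sum_{j=0}^n\pi_j\chi_{i+j},\qquad\psi_i=\varphi_{i+1}-\varphi_i.$$
Then $\varphi_0$ has integral $1$ and its moments of orders $1,\dots,n$ vanish, so $\widehat{\psi_0}(\xi)=O(|\xi|^{n+1})$. In any Banach space, if $0<\lambda<1$ and $(a_{i+1}-\lambda a_i)/(1-\lambda)\to a$, then $a_i\to a$. Applying this $n$ times,
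\begin{equation}\label{seq}
\sum_j\pi_ja_{i+j}\to a\quad\Longrightarrow\quad a_i\to a.
\end{equation}

We begin with an $L^2$ estimate. Let $\Omega\subset GL_n(\R)\subset\R^{n^2}$ be a closed cube. Choose $R$ so that $|g^{-1}y|\leq R$ whenever $g\in\Omega$ and $\dist(y,\spt\mu)\leq1$. For $f\in C_c^\infty(\R^n)$, Plancherel's theorem gives
$$\int\|f(g(w,\cdot))\|^2\,dw=|\det g|^{-1}\int|\widehat f(\xi)|^2\big(1+|(g_j\cdot\xi)_{j>d}|\big)^{u-l}\,d\xi,$$
where the $g_j$ are the columns of $g$. If $g$ is uniformly distributed in $\Omega$, the vector $(g_j\cdot\xi)_{j>d}$ has a density which is $O(|\xi|^{-l})$ and is supported in a ball of radius $O(|\xi|)$ about the origin. Since $u>0$, it follows that
\begin{equation}\label{L2}
\int_\Omega\int\|f(g(w,\cdot))\|^2\,dw\,dg\lesssim\int|\widehat f(\xi)|^2(1+|\xi|)^{s-n-c}\,d\xi.
\end{equation}
Let $\delta=2^{-i}$. If $f=\delta^{|\alpha|}\partial^\alpha(\mu*\psi_i)$ for a fixed multi-index $\alpha$, then $|\widehat f(\xi)|^2\lesssim|\delta\xi|^c|\widehat\mu(\xi)|^2$, so by \eqref{energy} the right side of \eqref{L2} is $O(\delta^c)$.

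Consider the $\cS$-valued function $F_i(g,w)=(\mu*\psi_i)(g(w,\cdot))$. A derivative of $F_i$ of order $j$ in $(g,w)$ is a sum of terms $\partial^\alpha(\mu*\psi_i)(g(w,z))$, $|\alpha|\leq j$, multiplied by polynomials in $(g,w,z)$. These terms vanish for $|(w,z)|>R$, and multiplication by a function in $C_c^\infty(\R^l)$ is bounded on $\cS$. So this derivative has squared $L^2$ norm $O(\delta^{c-2j})$. Divide $\Omega$ into $2^{in^2}$ congruent cubes $J$, divide $\R^d$ into cubes $Q$ of side $\delta$, and put $a(J,Q)=\sup_{J\times Q}\|F_i\|^2$. The Sobolev inequality on each box $J\times Q$ yields
\begin{equation}\label{sum}
\sum_{J,Q}a(J,Q)\lesssim\delta^{c-n^2-d}.
\end{equation}

Next we define the exceptional set. Fix $\eta>0$ and let $S_J$ be the union of the cubes $Q$ with $a(J,Q)>\delta^{2\eta}$. Call $(g,v)\in\Omega\times(-1,1)^m$ \emph{bad at level $i$} if $g$ lies in a cube $J$ for which either
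$$\delta^d\sum_Qa(J,Q)>\delta^{2\eta}\qquad\mbox{or}\qquad\sup_{x\in\R^m}\cL^1\{\tau:(x+\tau v,\tau)\in S_J\}>\delta^\eta.$$
By \eqref{sum}, the pairs of the first kind can be covered by $O(\delta^{c-n^2-m-2\eta})$ balls of radius $\delta$. By Theorem \ref{kak} with $\epsilon=\eta$ and $\lambda=\delta^\eta$, the number of balls needed for the pairs of the second kind is
$$\lesssim\delta^{1-\eta-d\eta}\sum_JN_\delta(S_J)\lesssim\delta^{c-n^2-m-(d+3)\eta}.$$
So the pairs that are bad at infinitely many levels form a set of dimension at most $n^2+m-c+(d+3)\eta$. Call $(g,v)\in GL_n(\R)\times(-1,1)^m$ \emph{good} if, for some cube $\Omega\ni g$ and some $\eta>0$, it is bad at only finitely many levels. The pairs that are not good form a set $Y$ with $\hd Y\leq n^2+m-c$.

To a pair $(g,v)$ we attach the invertible linear map
$$G(x,\tau,z)=g(x+\tau v,\tau,z),\qquad(x,\tau,z)\in\R^m\times\R\times\R^l,$$
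and the orthogonal complement $V(g,v)$ of $G(\{0\}\times\R\times\R^l)$. The map $(g,v)\mapsto V(g,v)$ is a submersion onto $G_{n,m}$. Let $X$ consist of those $V$ whose whole preimage lies in $Y$. A submersion is locally a coordinate projection, so Lemma \ref{slice} gives $\hd X\leq m(n-m)-c$, as required.

Now let $V=V(g,v)$ with $(g,v)$ good. The fibres of $\proj_V$ are the planes $G(\{x\}\times\R\times\R^l)$, and we use $x$ as a linear coordinate on $V$. Define continuous $\cS$-valued functions
$$H_i(x,\tau)=(\mu*\varphi_i)(G(x,\tau,\cdot)),\qquad h_i(x,\tau)=(\mu*\chi_i)(G(x,\tau,\cdot)).$$
Since $H_{i+1}(x,\tau)-H_i(x,\tau)=F_i(g,(x+\tau v,\tau))$, for all large $i$ we have
\begin{gather}
\sup_x\cL^1\{\tau:\|H_{i+1}(x,\tau)-H_i(x,\tau)\|>2^{-i\eta}\}\leq2^{-i\eta},\label{unif}\\
\iint\|H_{i+1}(x,\tau)-H_i(x,\tau)\|^2\,dx\,d\tau\leq2^{-2i\eta}.\label{mean}
\end{gather}
By \eqref{unif} and the Borel--Cantelli lemma, for \emph{every} $x$ the sequence $H_i(x,\tau)$ converges in $\cS$ for almost all $\tau$. Call the limit $H(x,\tau)$. By \eqref{seq} it is also the limit of the non-negative functions $h_i(x,\tau)$. Hence it is a measure, supported in $\{z:G(x,\tau,z)\in\spt\mu\}$. Pairing with a test function equal to $1$ on $\{|z|\leq R\}$ shows that the integrals of the $h_i(x,\tau)$ over $\R^l$ converge. Fatou's lemma and Fubini's theorem now give (ii).

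For (i), put
$$\Phi(x)=\int_{-R}^R\min\{1,\|H(x,\tau)\|\}\,d\tau,$$
and define $\Phi_i$ in the same way from $H_i$. The $\Phi_i$ are continuous and converge pointwise to $\Phi$. By \eqref{unif}, $|\Phi_{i+1}-\Phi_i|\leq(2R+1)2^{-i\eta}$ for large $i$. So $\Phi$ is continuous and $U=\{x:\Phi(x)>0\}$ is open. If $x\in U$, then $H(x,\tau)\neq0$ for a set of $\tau$ of positive length. For each such $\tau$ the set $\{z:G(x,\tau,z)\in\spt\mu\}$ has dimension at least $u$. By Lemma \ref{slice}, the fibre over $x$ meets $\spt\mu$ in dimension at least $u+1=t$.

Finally, $H_i\to H$ in $L^2(\R^d;\cS)$ by \eqref{mean}, while $\mu*\varphi_i\to\mu$ as distributions. Thus for $\theta\in C_c^\infty(\R^m)$,
$$\int\theta\circ\proj_V\,d\mu=|\det G|\iint\theta(x)\,H(x,\tau)(\R^l)\,d\tau\,dx.$$
So the projection of $\mu$ has a density which vanishes outside $U$. This proves (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
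Take $t'>t$ and $s'<s$ with $m+t'<s'$. By Frostman's lemma, some compact subset of $E$ carries a non-zero measure of finite $s'$-energy. This measure satisfies \eqref{energy} with exponent $s'$. Proposition \ref{key}(i) gives the conclusion for $V$ outside a set $X(s',t')$ of dimension at most $m(n-m)+m+t'-s'$.

If $0<\cH^s(E)<\infty$, the upper density theorem allows us to write $\cH^s|_E$ as a countable sum of measures of finite $s'$-energy with compact supports in $E$, as in \cite{FM}. We then apply the proposition to each of these, and take the union of the exceptional sets and the union of the open sets.

In either case, let $X$ be the intersection of the sets $X(s',t')$ along a sequence with $s'\to s$ and $t'\to t$.
\end{proof}

Letting $t$ increase to $s-m$ through a sequence, we get a strong theorem in the sense of \cite{FM}.

\begin{cor}
Let $E\subset\R^n$ be a Borel set with $s=\hd E>m+1$. For almost all $V\in G_{n,m}$, the set $\proj_V(E\setminus Z)$ has non-empty interior for every $Z\subset\R^n$ with $\hd Z<s-m$.
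\end{cor}

Neither inequality can be relaxed. If $\cH^s(E)<\infty$ and $V$ is given, then almost all fibres meet $E$ in dimension at most $s-m$, and removing a countable dense family of these destroys the interior. For the other inequality we recall the standard example. Let $B\subset\R^{m+1}$ be a Borel null set containing a line in every direction, and let $E=\R^{m+1}\setminus(B+\mathbb Q^{m+1})$. Then $\hd E=m+1$, and every linear image of $E$ in $\R^m$ has empty interior.

We now show that \eqref{exc} is always sharp. The construction is in the spirit of the number-theoretic examples in \cite{KM,Fal2}.

\begin{theo}\label{sharp}
Let $m\geq1$ and $m+1\leq s\leq n$. There is a compact set $E\subset\R^n$ with $\hd E=s$ for which equality holds in \eqref{exc}.
\end{theo}

\begin{proof}
Passing to a compact subset only enlarges the exceptional set. So it is enough to find $E$ with $\hd E\geq s$ whose exceptional set has at least the stated dimension. Put $N=n-1$, $\sigma=s-1$ and $\beta=n+1-s$, so that $\sigma,\beta\in[1,N]$ and $\sigma+\beta=N+1$. We use the maximum norm on $\R^N$. Let $1=\delta_0>\delta_1>\cdots$ decrease sufficiently rapidly. With a small constant $c>0$ depending on $n$, set
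$$\epsilon_j=c\,4^{-j}\delta_{j-1}^N,\quad q_j=\delta_j^{-\beta/N},\quad R_j=\lfloor\epsilon_j/\delta_j\rfloor,\quad\rho_j=q_j\epsilon_j^{-1}R_j^{-1-1/N}.$$
Then $\rho_j\geq\delta_j$ and $\rho_j=\delta_j^{\sigma/N+o(1)}$. Let
$$\Gamma_j=\{q_jp/r:p\in\Z^N,\ r=1,\dots,R_j\}.$$

By Dirichlet's theorem, every point of $\R^N$ is within $r^{-1}R_j^{-1/N}$ of some $p/r$ with $1\leq r\leq R_j$. The points for which this happens with $r\leq\epsilon_jR_j$ form a periodic set of density at most $2^N\epsilon_j$. Scaling by $q_j$ and averaging over translations, we find $\omega_j\in\R^N$ such that all of $[0,1]^N$, apart from a set of measure at most $2^N\epsilon_j$, lies within $\rho_j$ of $\Gamma_j-\omega_j$. So every cube of side $\delta_{j-1}$ in $[0,1]^N$ contains $\lceil c(\delta_{j-1}/\rho_j)^N\rceil$ closed cubes of side $\delta_j$ whose centres are $3\rho_j$-separated points of $\Gamma_j-\omega_j$.

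Starting from $[0,1]^N$ and selecting such cubes at each stage, we obtain a Cantor set $E'$. Its natural measure gives each cube of stage $j$ mass $M_j=\delta_j^{\sigma+o(1)}$. A ball of radius $r\in[\delta_j,\delta_{j-1}]$ has mass $O(M_j)$ if $r\leq\rho_j$, and mass $O(M_{j-1}(r/\delta_{j-1})^N)$ otherwise. Hence $\hd E'\geq\sigma$. In the same way, or trivially if $\beta=N$, the set
$$\Theta=\{a\in[0,1]^N:\dist(a,q_j^{-1}\Z^N)\leq\delta_j\mbox{ for all }j\geq1\}$$
has dimension at least $\beta$.

For each cube of stage $j$ fix a representation $q_jp/r-\omega_j$ of its centre, and put $r_j(x)=r$ for $x$ in that cube. Define the compact set
$$E=\big\{(x,y)\in E'\times[0,1]:\dist\big(y,(jr_j(x))^{-1}\Z\big)\geq3N\delta_j\mbox{ for all }j\geq1\big\}.$$
The section of $E$ over each $x\in E'$ has length at least $1-\sum_j6N\delta_j(jR_j+1)\geq1/2$. Integrating Lebesgue measure on these sections against the measure on $E'$, we see that $\hd E\geq\sigma+1=s$.

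Let $a\in\Theta$ and choose $a_j\in q_j^{-1}\Z^N$ within $\delta_j$ of $a$. For $x\in E'$ the number $a\cdot x+a_j\cdot\omega_j$ is within $2N\delta_j$ of $r_j(x)^{-1}\Z$. It follows that $\{a\cdot x+y:(x,y)\in E\}$ misses $j^{-1}\Z-a_j\cdot\omega_j$ for every $j$, and so has empty interior. Therefore $\proj_VE$ has empty interior whenever $V$ contains $(a,1)$ for some $a\in\Theta$.

Intersection with $\R^N\times\{1\}$ identifies an open subset of $G_{n,m}$ with the space of affine $(m-1)$-planes in $\R^N$. Those planes parallel to $W\in G_{N,m-1}$ that meet $\Theta$ are parametrized by $\proj_{W^\perp}\Theta$. Since $\beta\leq n-m=\dim W^\perp$, this set has dimension at least $\beta$ for almost all $W$, by the projection theorem. By Lemma \ref{slice} the exceptional set has dimension at least $(m-1)(n-m)+\beta=m(n-m)+m+1-s$.
\end{proof}

\section{Sets in planes}

We turn to sets that meet many $k$-planes in positive measure. The next theorem says that such a set has positive volume as soon as the directions of the planes form a set of dimension greater than $k(n-k-1)+1$.

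\begin{theo}\label{planes}
Let $2\leq k\leq n-1$ and let $A\subset\R^n$ be a Borel set with $\cL^n(A)=0$. Then
$$\hd\big\{W\in G_{n,k}:\cL^k(A\cap(W+y))>0\mbox{ for some }y\in\R^n\big\}\leq k(n-k-1)+1,$$
and equality holds for some such $A$.
\end{theo}

\begin{proof}
We may assume that $A$ is bounded. Choose uniformly bounded open sets $U_j\supset A$ with $\cL^n(U_j)\leq4^{-j}$, and let $\mu$ have density $\sum_j1_{U_j}$. This density is in $L^2$, so \eqref{energy} holds with $s=n$. Also $\mu*\chi_i\to\infty$ at every point of $A$. Apply Proposition \ref{key}(ii) with $m=n-k$ and $1<t<k$. Outside a set of $V$ of dimension at most $k(n-k)-k+t$, every translate of $V^\perp$ meets $A$ in $\cL^k$ measure zero. Letting $t\to1$ gives the inequality.

For equality take $A=B\times\R^{n-2}$, where $B\subset\R^2$ is a Borel null set containing a line in every direction. Then $A$ contains a translate of every $W$ that is orthogonal to some unit vector of $\R^2\times\{0\}$. These $W$ form a set of dimension $k(n-k-1)+1$.
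\end{proof}

For hyperplanes this threshold was found by Oberlin \cite{Ob}. Fraser, Harris and Kroon \cite{FHK} obtained the threshold $k(n-k-1)+n/2$ when $k>n/2$, and further results are given by Li \cite{Li}. Sets containing a $k$-plane in every direction were treated by Falconer \cite{Fal1} for $k>n/2$, and the reduction of that problem to Kakeya estimates is due to Bourgain \cite{Bou}.

\section{Strong Marstrand theorems for curves}

Fix $1\leq m\leq n-1$. Let $\cA$ be the space of smooth maps from $[0,1]$ to the real $m\times n$ matrices, with the $C^\infty$ topology. Every smooth curve $V(t)$ in $G_{n,m}$ is the curve of row spaces of some $A\in\cA$ of constant rank $m$, and then $A(t)E$ and $\proj_{V(t)}E$ differ by a linear isomorphism. The rank condition is open, so we may work with matrices. We write $\pd$ for packing dimension.

\begin{theo}\label{curves}
$({\rm i})$ There is a dense set of $A\in\cA$, all of them restrictions of entire functions, with the following property. If $E\subset\R^n$ is $\cH^s$-measurable with $0<\cH^s(E)<\infty$ and $s>0$, there is $X\subset[0,1]$ with $\cL^1(X)=0$ such that
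$$\hd A(t)F=\min\{s,m\}$$
for all $t\in[0,1]\setminus X$ and all $F\subset E$ with $\cH^s(F)>0$. Moreover, for every Borel set $E$ we have $\hd A(t)E=\min\{\hd E,m\}$ for almost all $t$.

$({\rm ii})$ There is a residual set of $A\in\cA$ such that for every Borel set $E\subset\R^n$ we have $\pd A(t)E\geq\min\{\hd E,m\}$ for almost all $t$.
\end{theo}

Much less is known about curves in $G_{n,m}$ when $1<m<n-1$ than in the two extreme cases; see \cite{CSWZ}, where Marstrand's theorem is proved for generic surfaces in $G_{4,2}$. We shall use one known example. Identify $\R^n$ with the polynomials $p$ of degree less than $n$, and let
$$M(\tau)p=\big(p(\tau),p'(\tau),\dots,p^{(m-1)}(\tau)\big).$$
Gan, Guo and Wang \cite{GGW} proved that for every Borel set $E\subset\R^n$,
\begin{equation}\label{ggw}
\hd M(\tau)E=\min\{\hd E,m\}\quad\mbox{for almost all }\tau\in[0,1].
\end{equation}
Our curves will touch $M$ to higher and higher order at points far outside $[0,1]$, and the Kakeya inequality will carry information from $[0,1]$ to these points. For this we use a projective change of variable, as in Keleti \cite{Kel}, and the lifting of polynomial curves to lines from Nadjimzadah \cite{Nad}, who used it to prove a density theorem for curved Kakeya sets. We first discretize \eqref{ggw}.

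\begin{lem}\label{disc}
Let $0<\alpha<s\leq m$. There is an integer $k$ such that the following holds for all small $\delta$. Suppose that a compact set $F\subset B(0,1)$ carries a probability measure $\nu$ with $\nu(B(x,r))\leq\delta^{-1/k}r^s$ for all $x$ and $r$. Then $N_\delta(M(\tau)F)>\delta^{-\alpha}$ for some $\tau\in[0,\delta^{1/k}]$.
\end{lem}

\begin{proof}
Choose $k$ so that $\alpha'=\alpha+n/\sqrt k$ is less than $s'=s-n^2/\sqrt k$, and suppose that the conclusion fails for arbitrarily small $\delta$. Put $\ell=\delta^{1/k}$ and $\rho=\delta^{1/\sqrt k}$. Replace $F$ and $\nu$ by their images under $p\mapsto p(\ell\,\cdot)$. Then $\nu(B(x,r))\leq\ell^{-n^2}r^s$, and $N_\delta(M(\tau)F)\leq\delta^{-\alpha}$ for all $\tau\in[0,1]$. Now move each point to a nearest point of $\delta\Z^n$, and convolve with the uniform probability measure on $\rho\Z^n\cap[0,1]^n$. We get a probability measure $\nu_\delta$ on a finite set $F_\delta$, contained in a fixed ball, such that
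$$\nu_\delta(B(x,r))\lesssim r^{s'}\quad(r\geq\delta),\qquad N_\delta(M(\tau)F_\delta)\lesssim\delta^{-\alpha'}\quad(0\leq\tau\leq1).$$
Indeed, for $r\geq\rho$ the first bound comes from the convolution, and for $r<\rho$ we have $\ell^{-n^2}\leq r^{-n^2/\sqrt k}$.

Take a sequence of such scales $\delta_j\to0$, decreasing so fast that $\prod_{i<j}\#F_{\delta_i}=\delta_j^{-o(1)}$. Let $\Delta_0=1$, $\Delta_j=\delta_1\cdots\delta_j$ and $E=\sum_{j\geq1}\Delta_{j-1}F_{\delta_j}$. Choose the summands independently according to the $\nu_{\delta_j}$. Conditioning on them one at a time shows that a ball of radius $r\in[\Delta_j,\Delta_{j-1}]$ has probability at most $C^jr^{s'}$. Thus $\hd E\geq s'$. But for each $\tau$ the set $M(\tau)E$ is covered by $\delta_j^{-\alpha'-o(1)}$ balls of radius $\Delta_j$, so it has dimension at most $\alpha'$. This contradicts \eqref{ggw}.
\end{proof}

Call a measure $\mu$ \emph{$s$-Frostman} if it is supported in $B(0,1)$ and $\mu(B(x,r))\leq r^s$ for all $x$ and $r$. Let $\lambda(\delta)=(\log_2\delta)^{-2}$. Let $T_\delta(A,\mu,\alpha)$ be the set of $t\in[0,1]$ for which some union $K$ of at most $\delta^{-\alpha}$ closed $\delta$-balls satisfies $\mu(A(t)^{-1}K)\geq\lambda(\delta)$. We say that $A$ has \emph{contact of order $k$} at $t_*$ if $A(t_*+\tau)-M(\tau)=O(\tau^k)$ as $\tau\to0$.

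\begin{lem}\label{transfer}
Let $0<\alpha<s\leq m$. There is an integer $k=k(\alpha,s)$ such that for all $D,B\geq1$ and $t_*\geq3$ there is $\delta_*=\delta_*(\alpha,s,D,B,t_*)>0$ with the following property. Let $A$ be a matrix polynomial of degree at most $D$, with contact of order $k$ at $t_*$, and with $\|A\|\leq B$ on the complex disc $|t|\leq t_*+2$. If $\delta\leq\delta_*$ and $\|\tilde A-A\|\leq2\delta$ on $[0,1]$, then for every $s$-Frostman measure $\mu$,
$$\cL^1\big(T_\delta(\tilde A,\mu,\alpha)\big)\leq\lambda(\delta).$$
\end{lem}

\begin{proof}
Fix $\epsilon>0$ with $\alpha+2\epsilon<s$, and take $k$ from Lemma \ref{disc} for the pair $\alpha+2\epsilon,s$. Implicit constants will depend only on $n,\alpha,s,D,B$ and $t_*$. Write $\lambda=\lambda(\delta)$ and suppose that the conclusion fails.

Then there is a $\delta$-separated set $T\subset[0,1]$ with $\lambda/2\leq\delta\,\#T\leq2$, and for each $t\in T$ a union $K_t$ of at most $\delta^{-\alpha}$ closed $3\delta$-balls with $\mu(A(t)^{-1}K_t)\geq\lambda$. The function $z\mapsto\delta\,\#\{t\in T:A(t)z\in K_t\}$ is at most $2$ and has $\mu$-integral at least $\lambda^2/2$. So it is at least $\lambda^2/4$ on a compact set $F\subset B(0,1)$ with $\mu(F)\geq\lambda^2/8$. We claim that
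\begin{equation}\label{every}
N_\delta(A(t')F)\lesssim\delta^{-\alpha-\epsilon}\lambda^{-2(mD+1)}\quad\mbox{for every }t'\in[t_*,t_*+1].
\end{equation}

For $z\in F$ write $\sigma^DA(t'-1/\sigma)z=\sum_{j=0}^Da_j\sigma^j$. The vectors $a_j\in\R^m$ are bounded and $a_D=A(t')z$. Given $v_1,\dots,v_{D-1}\in[0,1]^m$, put $v_0=0$, $v_D=a_D$ and
$$y_j(\sigma)=a_j-v_j+\sigma v_{j+1},\qquad j=0,\dots,D-1.$$
This defines a line in $\R^{mD+1}$ of slope $(v_1,\dots,v_D)$, and $\sum_j\sigma^jy_j(\sigma)=\sigma^DA(t'-1/\sigma)z$.

For $t\in T$ let $\sigma_t=1/(t'-t)$. These numbers are comparable to $1$ and are separated by distances $\gtrsim\delta$. For a large constant $R$, let $S$ be the set of $(y_0,\dots,y_{D-1},\sigma)\in[-R,R]^{mD+1}$ such that, for some $t\in T$,
$$|\sigma-\sigma_t|\leq\delta\quad\mbox{and}\quad\dist\Big(\sum_j\sigma^jy_j,\ \sigma_t^DK_t\Big)\leq R\delta.$$
Then $N_\delta(S)\lesssim\delta^{-1-\alpha-m(D-1)}$. By the choice of $F$, each of our lines lies in $S$ for a set of $\sigma$ of length $\gtrsim\lambda^2$. Their slopes fill $[0,1]^{m(D-1)}\times A(t')F$, so Theorem \ref{kak} in $\R^{mD+1}$ gives \eqref{every}.

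By the Schwarz lemma, $\|A(t_*+\tau)-M(\tau)\|\lesssim\delta$ for $0\leq\tau\leq\delta^{1/k}$. So if $\delta$ is small, \eqref{every} gives $N_\delta(M(\tau)F)\leq\delta^{-\alpha-2\epsilon}$ for all such $\tau$. As $8\lambda^{-2}\leq\delta^{-1/k}$ for small $\delta$, this contradicts Lemma \ref{disc} with $\nu=\mu|_F/\mu(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
We first observe that a point of contact can be created by a small perturbation of bounded degree. Let $A$ be a matrix polynomial of degree at most $D$, let $\omega\neq0$ be a real scalar polynomial, and let $k\geq1$. For large $t_*$ let $Q$ be the Taylor polynomial of degree $k-1$ at $t_*$ of
$$\frac{M(t-t_*)-A(t)}{\omega(t)\,t^{D+k}},$$
and put $P(t)=\omega(t)t^{D+k}Q(t)$. Then $A+P$ has contact of order $k$ at $t_*$, and the degree of $P$ is bounded independently of $t_*$. By Cauchy's estimates on $|t-t_*|\leq1$, the Taylor coefficients of $Q$ at $t_*$ are $O(t_*^{-k})$. Hence $P\to0$ locally uniformly in $\mathbb C$ as $t_*\to\infty$.

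List the pairs of rationals $0<\alpha<s<m$ as $(\alpha_j,s_j)$, $j\geq1$, and let $k_j=k(\alpha_j,s_j)$.

\medskip
(i) Let $A_0$ be any matrix polynomial, let $0<\delta_0<1$ and put $t_0=3$. We construct polynomials $A_j$, points $t_j$ and numbers $\delta_j,B_j$ inductively. At step $j$ we use the observation above with $A=A_{j-1}$, $k=k_j$ and $\omega(t)=\prod_{1\leq i<j}(t-t_i)^{k_i}$. It provides a bound $D_j$ for the degree of $A_{j-1}+P$ \emph{before} $t_*$ is chosen. First take $0<\delta_j\leq\delta_{j-1}/2$ with
$$\delta_j\leq\delta_*(\alpha_i,s_i,D_j,B_i,t_i)\quad\mbox{for }1\leq i<j.$$
Then take $t_j=t_*>t_{j-1}+1$ so large that $\|P\|\leq\delta_j$ on $|t|\leq t_{j-1}+2$. Put $A_j=A_{j-1}+P$ and $B_j=1+\sup_{|t|\leq t_j+2}\|A_j(t)\|$.

For $1\leq i\leq j$, the polynomial $A_j$ has contact of order $k_i$ at $t_i$ and is bounded by $B_i$ on $|t|\leq t_i+2$. The $A_j$ converge to an entire function $A$ with $\|A-A_0\|\leq\delta_0$ on $|t|\leq5$, so the limits obtained in this way are dense in $\cA$. If $\delta_{j+1}<\delta\leq\delta_j$, then $\|A-A_j\|\leq2\delta$ on $[0,1]$. Lemma \ref{transfer} therefore shows that, for each $i$ and each $s_i$-Frostman measure $\mu$,
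$$\cL^1\big(T_\delta(A,\mu,\alpha_i)\big)\leq\lambda(\delta)\quad\mbox{for all }\delta\leq\delta_{i+1}.$$

By the Borel--Cantelli lemma, almost every $t$ lies in $T_{2^{-r}}(A,\mu,\alpha_i)$ for only finitely many integers $r$. Fix such a $t$, and suppose that $\hd A(t)F<\alpha_i$. For every $r_0$ we can cover $A(t)F$ by balls of radii $2^{-r}$, $r\geq r_0$, using at most $2^{r\alpha_i}$ of radius $2^{-r}$. For large $r_0$ this gives $\mu(F)\leq\sum_{r\geq r_0}r^{-2}$, and so $\mu(F)=0$.

Now let $0<\cH^s(E)<\infty$. For each $i$ with $s_i<s$, the upper density theorem shows that $\cH^s|_E$ is a countable sum of multiples of translates of $s_i$-Frostman measures. Let $X$ be the union of the countably many corresponding null sets of $t$. If $t\notin X$ and $F\subset E$ has $\cH^s(F)>0$, then $\hd A(t)F\geq\alpha_i$ for all these $i$. Thus $\hd A(t)F\geq\min\{s,m\}$, and the reverse inequality is trivial. The statement for Borel sets follows in the same way from Frostman's lemma.

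\medskip
(ii) For $i,r\geq1$ let $\cA_{i,r}$ be the set of $A\in\cA$ for which there is $\delta<2^{-r}$ such that $\cL^1(T_\delta(A,\mu,\alpha_i))\leq\lambda(\delta)$ for all $s_i$-Frostman measures $\mu$. By Lemma \ref{transfer}, $\cA_{i,r}$ contains a neighbourhood of every polynomial with contact of order $k_i$ at some $t_*\geq3$. These polynomials are dense, so $\bigcap_{i,r}\cA_{i,r}$ is residual.

Let $A$ belong to this intersection, and let $E$ be a Borel set with $\hd E>s_i$. After a translation, $E$ carries a non-zero $s_i$-Frostman measure $\mu$. By the Borel--Cantelli lemma, for almost every $t$ there are arbitrarily small $\delta$ with $t\notin T_\delta(A,\mu,\alpha_i)$. For such $t$, every bounded set $K$ with $\mu(A(t)^{-1}K)>0$ has upper box dimension at least $\alpha_i$. Any countable cover of $A(t)E$ by bounded sets includes such a set, so $\pd A(t)E\geq\alpha_i$. Taking the supremum over $i$ completes the proof.
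\end{proof}

One expects Theorem \ref{curves}(i) to hold for every analytic curve for which it holds when $E$ is a linear subspace. One also expects $A(t)E$ to have positive measure for almost all $t$ when $\hd E>m$. We have not proved either statement. Our argument needs points of high order contact with $M$, which a general curve does not have, and the factor $\delta^{-\epsilon}$ in \eqref{every} prevents it from detecting positive measure.

\end{document}
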